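\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{exs}[thm]{Examples}
\newtheorem{rem}[thm]{Remark}
\newtheorem{facts}[thm]{Facts}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\be}{\begin{enumerate}[(1)]}
\newcommand{\ee}{\end{enumerate}}
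\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\nor}{\mathrm{nor}}
\newcommand{\nuc}{\mathrm{nuc}}
\newcommand{\brho}{\boldsymbol{\rho}}
\newcommand{\bomega}{\boldsymbol{\omega}}

\begin{document}

\title{Isomorphisms of free graph $C^*$-algebras:\\
{\large classification by $K$-theory and the von Neumann completion}}
\author{Claude}
\date{Autonomous unpublished manuscript}
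\maketitle

\begin{abstract}
Hartglass and Penneys attached a semicircular $C^*$-algebra to a weighted graph and computed its $K$-theory.
We allow arbitrary modular data in place of the weighting, with no assumption of traciality or almost periodicity, and we classify the isomorphisms between the infinite dimensional simple unital corners of the resulting algebras.
Up to approximate unitary equivalence, such an isomorphism amounts to an isomorphism of $K$-theory together with an outer isomorphism of the von Neumann completions.
We also classify all the non-tracial algebras, whether or not they are simple or unital.
In particular, two free Araki-Woods $C^*$-algebras are isomorphic exactly when their factors are.
The main analytic tool is an entropy inequality for the free Ornstein-Uhlenbeck semigroup.
\end{abstract}

\section{Introduction}

Voiculescu's free Gaussian functor \cite{Voi} turns a real Hilbert space into a semicircular subalgebra of a Toeplitz algebra, whose weak closure is a free group factor.
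The construction can be varied in two ways.
Changing the position of the real subspace gives Shlyakhtenko's free Araki-Woods factors \cite{Shl97}.
Replacing the Hilbert space by a Hilbert bimodule gives operator-valued semicircular systems \cite{Pim,Shl99}, which underlie the Guionnet-Jones-Shlyakhtenko (GJS) construction of subfactors from planar algebras \cite{GJS}.

In \cite[Theorem B]{HP}, Hartglass and Penneys associated to a graph $\Lambda$ with vertex weighting $\mu$ the \underline{free graph algebra} $\cS(\Lambda,\mu)$.
It is the semicircular algebra of a real subspace of a Cuntz-Krieger bimodule, and they showed that it has the $K$-theory of the vertex set.
They asked when two such algebras are isomorphic \cite[Subsection 5.3]{HP}.
Ideals, traces, and the positive cone were determined in \cite{HP2,Har17}.
Hartglass and Nelson \cite{HN} moved the weights to the edges, which in general destroys the trace, and identified the von Neumann completions for finite graphs.

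The isomorphism theory of tracial reduced free products has recently been transformed.
After work of Hirshberg and Phillips on infinite free products \cite{HiP} and OpenAI's proof that the free group factors are isomorphic \cite{OAI}, Shlyakhtenko showed that Voiculescu's algebras $\cS_n$, $2\leq n\leq\infty$, are all isomorphic \cite{Shl26}.
Elliott, Li, and Niu then classified a large family of tracial reduced free products of nuclear $C^*$-algebras by the Elliott invariant \cite{ELN}.
These theorems require a trace.
They also leave the isomorphisms themselves unclassified: an example in \cite{ELN} shows that $K$-theory and traces do not determine an automorphism up to approximate unitary equivalence.

In this article, we remove the trace from the isomorphism problem for free graph algebras, and we identify the missing invariant for isomorphisms.
We work with \underline{edge spaces} $H$ over a countable vertex set $V$ (Definition \ref{defn:Edge}).
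These encode real subspaces of Cuntz-Krieger bimodules with arbitrary modular spectrum.
Their semicircular algebras $\cS(H)$ include those of \cite{HP}, those of \cite{HN}, and all separable free Araki-Woods $C^*$-algebras.
We call $H$ \underline{admissible} if its graph is connected and is not a point, a single loop, or $A_2$.
The semicircular generators then generate a simple ideal $\cI(H)$ with commutative quotient, and the weak closure $\cR(H)$ of this ideal is a factor.
By a \underline{simple corner} we mean an algebra $p\cS(H)p$, where $H$ is admissible and $p\in\cI(H)$ is a non-zero projection.
If $\cS(H)$ is simple and unital, it is itself a simple corner.

\begin{thmalpha}\label{thm:A}
Let $A$ and $B$ be simple corners with von Neumann completions $M$ and $N$.
Every isomorphism $\Theta:A\to B$ extends to an isomorphism $\overline\Theta:M\to N$.
The assignment $\Theta\mapsto([\overline\Theta],K_0(\Theta))$ is a bijection from the approximate unitary equivalence classes of isomorphisms $A\to B$ onto the set of pairs $([\Phi],\kappa)$, where
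\begin{itemize}
\item $[\Phi]$ is an isomorphism $M\to N$ modulo inner automorphisms, and
\item $\kappa:K_0(A)\to K_0(B)$ is a group isomorphism preserving the class of the unit and, when the factors are finite, the pairing with the trace.
\end{itemize}
\end{thmalpha}

\begin{cor*}
\mbox{}
\be
\item
Two separable free Araki-Woods $C^*$-algebras $\Gamma(H_\R,U_t)$ with $\dim H_\R\geq2$ are isomorphic if and only if their factors are isomorphic.
For each such algebra $A$, including $A=\cS_n$, we have $\Aut(A)/\overline{\Inn}(A)\cong\Out(A'')$.
\item
Let $A$ be the zeroth GJS $C^*$-algebra of a factor planar algebra with modulus greater than $1$ and principal graph $\Gamma$. Then
$$
\Aut(A)/\overline{\Inn}(A)\cong\Out(A'')\times\Aut(\Z[V(\Gamma)],\star,\dim),
$$
where the last group consists of the automorphisms of the free abelian group on the vertices which fix $\star$ and preserve the quantum dimension.
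\ee
\end{cor*}

Thus every theorem on the isomorphism or non-isomorphism of free Araki-Woods factors, such as those of \cite{Shl97,HSV}, also holds for the $C^*$-algebras.

In the non-tracial case we can dispense with simplicity and the unit.
Each vertex has a weighted degree $\deg(v)$, which for a weighted graph is the total weight of the edges leaving $v$.
Let $V_+$ be the set of vertices with $\deg(v)>1$, let $V_-$ be the set of vertices of finite valence with $\deg(v)<1$, and let $V_0$ be the rest.
If $\cI(H)$ is unital, let $d(H)$ be the largest integer dividing the class of its unit in $K_0(\cI(H))$. Otherwise put $d(H)=0$.

\begin{thmalpha}\label{thm:B}
For admissible non-tracial edge spaces $H$, a complete isomorphism invariant of $\cS(H)$ consists of the isomorphism class of $\cR(H)$ and the numbers $|V_+|$, $|V_0|$, $|V_-|$, and $d(H)$.
For finite edge-weighted graphs, $\cR(H)$ may be replaced by the subgroup of $\R_{>0}$ formed by the weights of the loops.
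In particular, the simple non-tracial free graph algebras of finite graphs are classified by this group and the number of vertices.
\end{thmalpha}

We do not classify the factors $\cR(H)$ in general, and in the tracial case we only treat simple corners.

Both theorems come from a conjugacy theorem for weakly dense subalgebras of a factor.
Its hypothesis, which we call being \underline{nuclear at infinity} (Definition \ref{defn:NAI}), says roughly that the difference between the maximal and minimal tensor norms cannot be seen in small corners of the factor.
It is a uniform, one-sided relative of the Akemann-Ostrand property \cite{AO}.

\begin{thmalpha}\label{thm:C}
Let $A$ and $B$ be nuclear at infinity in the same factor $M$.
Suppose both are simple, satisfy the UCT, and have free $K_0$-group and trivial $K_1$-group.
Suppose also that either both are purely infinite, or $M$ is of type ${\rm II}_1$ and both have strict comparison with respect to its trace.
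Let $\kappa:K_0(A)\to K_0(B)$ be an isomorphism preserving the class of the unit and, in the second case, the trace.
Then there is a unitary $w\in M$ such that $wAw^*=B$ and $\Ad w$ induces $\kappa$.
The isomorphism $\Ad w:A\to B$ is unique up to approximate unitary equivalence.
\end{thmalpha}

The proof of Theorem \ref{thm:C} adapts Schafhauser's classification of lifts \cite{Sch1,Sch2,CGSTW} to non-nuclear embeddings.
It uses a variant of the state-kernel extension of Bouwen and Gabe \cite{BG} and Szab\'o's uniqueness theorem \cite{Sza}.
For related results on type III representations of nuclear $C^*$-algebras, see \cite{FKK}.

The main new ingredient is the proof that semicircular algebras are nuclear at infinity.
We use the free rotation and the coarse bimodule from Popa's spectral gap argument \cite{Pop}, but we measure the deformation by relative entropy.
A commutative precedent is the use of entropy to control small sets in factor of i.i.d.\ processes \cite{CHV}.
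None of our proofs uses the isomorphism of the free group factors.

\subsection{Outline}

Section \ref{sec:Background} contains the definitions and the results we quote.
In Section \ref{sec:Ideal}, we determine the structure of $\cI(H)$ and $\cR(H)$.
In Section \ref{sec:Entropy}, we prove the entropy inequality and deduce nuclearity at infinity.
Theorem \ref{thm:C} is proved in Section \ref{sec:Conjugacy}, and the remaining results in Section \ref{sec:Classification}.

\section{Background}\label{sec:Background}

\subsection{Edge spaces and their semicircular algebras}

\begin{defn}\label{defn:Edge}
An \underline{edge space} over a countable set $V$ is a separable Hilbert space $H=\bigoplus_{v,w\in V}H_{vw}$ with closed, densely defined, conjugate linear operators $S:H_{vw}\to H_{wv}$, where the operators for $(v,w)$ and $(w,v)$ are mutually inverse.
We write $\Delta=S^*S$.
The \underline{Fock space} is
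$$
\cF(H)=\ell^2(V)\oplus\bigoplus_{n\geq1}\ \bigoplus_{v_0,\dots,v_n}H_{v_0v_1}\otimes\cdots\otimes H_{v_{n-1}v_n},
$$
where $\delta_v\in\ell^2(V)$ is regarded as the empty path at $v$.
Let $p_v$ be the projection onto the paths starting at $v$.
For $\xi\in H_{vw}$, let $\ell(\xi)=p_v\ell(\xi)p_w$ be the left creation operator.
These operators generate a Toeplitz-Cuntz-Krieger algebra $\cT(H)$.
For $\xi\in H_{vw}$ in the domain of $S$, put
$$
Y(\xi)=\ell(\xi)+\ell(S\xi)^*.
$$
The \underline{semicircular algebra} $\cS(H)$ is generated by the $p_v$ and the $Y(\xi)$, and the \underline{edge ideal} $\cI(H)$ is the closed ideal generated by the $Y(\xi)$.
Their weak closures are $\cM(H)$ and $\cR(H)$.

The \underline{valence} of $v$ is $\dim p_vH$, and its \underline{weighted degree} is $\deg(v)=\Tr(\Delta|_{p_vH})$.
We call $H$ \underline{admissible} if some vertex has valence at least $2$, and the graph joining $v$ to $w$ whenever $H_{vw}\neq0$ is connected.
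\end{defn}

\begin{exs}\label{exs:Edge}
\mbox{}
\be
\item
Consider a countable directed graph with an edge reversal $e\mapsto\bar e$ and edge weights satisfying $\mu(\bar e)=\mu(e)^{-1}$, as in \cite{HN}.
Take the edges as an orthonormal basis of $H$, and set $Se=\sqrt{\mu(e)}\,\bar e$.
We write $Y_e=Y(e)$.
By diagonalizing $\Delta$, we see that every edge space for which $\Delta$ has pure point spectrum has this form.
\item
We call $H$ \underline{tracial} if there is a vertex weighting $\mu$ with $\Delta=\mu(w)/\mu(v)$ on $H_{vw}$.
The corresponding algebras are exactly the $\cS(\Lambda,\mu)$ of \cite{HP}.
A connected edge-weighted graph is tracial if and only if the product of the weights along every loop is $1$.
\item
If $V$ is a point, $\cS(H)$ is the free Araki-Woods $C^*$-algebra of the real subspace $\{\xi\mid S\xi=\xi\}$, and every separable one arises in this way \cite{Shl97}.
\ee
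\end{exs}

Fix a unit vector $\Omega=\sum_vc_v\delta_v$ with all $c_v>0$.
We write $\varphi$ for its vector state, for every edge space over $V$.

\begin{facts}\label{facts:Fock}
For (2)--(4), see \cite{Shl97,Shl99,HN}.
\be
\item
$\cT(H)$ is nuclear, so $\cS(H)$ is exact.
The inclusion $C_0(V)\hookrightarrow\cS(H)$ is a $KK$-equivalence.
This is Germain's theorem \cite{Ger}, \cite[Theorem 2.8]{HP}, applied over the unitization of $C_0(V)$ to the closed real span of the vectors $\xi+S\xi$.
\item
$\Omega$ is cyclic and separating for $\cM(H)$.
On paths from $v$ to $w$, its modular unitary group is $(c_v/c_w)^{2it}\Delta^{it}\otimes\cdots\otimes\Delta^{it}$.
Its modular conjugation $J$ reverses tensors and applies the polar part of $S$ to each letter.
Thus $J\ell(\xi)J$ is a right creation operator.
\item
The polynomials in the generators are spanned by the $p_v$ and the Wick words
$$
W(\xi_1\otimes\cdots\otimes\xi_n)=\sum_{k=0}^n\ell(\xi_1)\cdots\ell(\xi_k)\ell(S\xi_{k+1})^*\cdots\ell(S\xi_n)^*.
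$$
\item
$\cM(H\oplus H')$ is the free product of $\cM(H)$ and $\cM(H')$ with amalgamation over $\ell^\infty(V)$, and there are $\varphi$-preserving normal conditional expectations onto both.
A unitary of $H$ which preserves each $H_{vw}$ and commutes with $S$ induces a $\varphi$-preserving automorphism of $\cM(H)$.
\item
For a finite admissible weighted graph, $\cM(H)$ is the direct sum of a factor and finitely many copies of $\C$.
In the tracial case the factor is an interpolated free group factor \cite{Har13}.
Otherwise it is the almost periodic free Araki-Woods factor $T_G$, where $G$ is the group of weights of loops \cite{HN}.
These factors are not injective, and $T_G\cong T_{G'}$ if and only if $G=G'$ \cite{Shl97}.
\ee
\end{facts}

\begin{nota}
Enumerate $V$.
Let $H^{[n]}$ be the spectral subspace of $\Delta$ for $[1/n,n]$ inside the sum of the $H_{vw}$ with $v,w$ among the first $n$ vertices.
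It is a direct summand of the edge space $H$ on which $S$ is bounded.
Let $\cW$ be the unital $*$-algebra generated by the $p_v$ and the $Y(\xi)$ with $\xi\in\bigcup_nH^{[n]}$.
Its closure is $\cS(H)+\C1$.
Each $a\in\cW$ is entire for the modular group, so $\varphi(a^*\,\cdot\,a)$ is dominated by a multiple of $\varphi$, on $\cM(H)$ and on every $\cM(H\oplus H')$.
\end{nota}

The next estimate is a relative form of a well-known one, cf.\ \cite{HoR}.

\begin{lem}\label{lem:Degree}
The projection $\Pi_n$ onto the Wick words with exactly $n$ letters from $H'$ extends to a map on $\cM(H\oplus H')$ of norm at most $2(n+1)$.
\end{lem}
\begin{proof}
Let $A_0=\cS(H)+\C1$.
The closed span $\cX$ of $A_0\ell(H')A_0$ is a Hilbert $A_0-A_0$ bimodule, and $\cF(H\oplus H')=\bigoplus_k\cX^{\otimes k}\otimes_{A_0}\cF(H)$.
A polynomial $x$ is a finite sum $\sum x_{k,l}\otimes1$, where $x_{k,l}\in\cK(\cX^{\otimes l},\cX^{\otimes k})$ and $\Pi_n(x)=\sum_{k+l=n}x_{k,l}\otimes1$.
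If $Q_k$ projects onto $\cX^{\otimes k}$ and $Q_{-1}=0$, then
$$
x_{k,l}=Q_kxQ_l-(Q_{k-1}xQ_{l-1})\otimes1_\cX.
$$
Hence $\|x_{k,l}\|\leq2\|x\|$.
Since $x\Omega\mapsto\Pi_n(x)\Omega$ is an orthogonal projection, Kaplansky's density theorem finishes the proof.
\end{proof}

\subsection{Relative entropy}

We write $\Ent(\omega|\psi)$ for Araki's relative entropy of normal positive functionals.
For density matrices it is $\Tr(\omega\log\omega-\omega\log\psi)$.

\begin{facts}\label{facts:Entropy}
For (1)--(3), see \cite{Ara} and \cite[Chapter 5]{OP}.
\be
\item
$\Ent$ is jointly lower semicontinuous, and it does not increase when both arguments are composed with a normal unital completely positive map.
\item
On $\{\omega\mid\omega\leq k\psi\}$, the function $\Ent(\,\cdot\,|\psi)$ is norm continuous and at most $\omega(1)\log k$.
\item
If $E$ is a normal conditional expectation and $\psi=\psi E$ is faithful, then
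$\Ent(\omega|\psi)=\Ent(\omega|\omega E)+\Ent(\omega E|\psi)$.
\item
If $\omega$ and $\psi$ are faithful and $\omega(1)=\psi(1)$, then
$$
\Ent(\omega|\psi)=\int_0^1(1-\lambda)\sup_x\big\{2\operatorname{Re}(\omega-\psi)(x)-\lambda\omega(x^*x)-(1-\lambda)\psi(xx^*)\big\}\,d\lambda .
$$
\ee
\end{facts}

Formula (4) is a version of Kosaki's variational formula, cf.\ \cite{LR}.
To check it, let $\xi$ be the vector of $\omega$, and let $D$ be the relative modular operator, so that $\|D^{1/2}x\xi\|^2=\psi(xx^*)$ and $\Ent(\omega|\psi)=-\langle\log(D)\xi,\xi\rangle$.
The supremum is $\langle(1-D)^2(\lambda+(1-\lambda)D)^{-1}\xi,\xi\rangle$.
Now use $\|D^{1/2}\xi\|=\|\xi\|$ and
$$
\int_0^1\frac{(1-\lambda)(1-s)^2}{\lambda+(1-\lambda)s}\,d\lambda=s-1-\log s.
$$

\subsection{Exactness and absorbing representations}

For a $C^*$-algebra $B$, we write $B_\infty=\ell^\infty(B)/c_0(B)$.

\begin{facts}\label{facts:Exact}
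Let $A$ be exact.
\be
\item
If a product $\pi\times\rho$ of commuting representations of $A$ and another $C^*$-algebra $C$ is continuous for the minimal norm, then so is the product map on $\pi(A)''\odot C$.
This is local reflexivity \cite[Sections 9.2--9.3]{BO}.
\item
A bounded sequence of nuclear completely positive maps $A\to B$ induces a nuclear map $A\to B_\infty$ \cite[Proposition 3.3]{Dad}.
\ee
\end{facts}

Let $A$ and $I$ be separable, with $I$ stable.
A completely positive map $\theta:A\to\Mult(I)$ is \underline{weakly nuclear} if $x^*\theta(\,\cdot\,)x:A\to I$ is nuclear for every $x\in I$.
Call a homomorphism $\beta:A\to\Mult(I)/I$ \underline{large} if its unital extension to the forced unitization $A^+$ is injective, and $\overline{eIe}$ is stable and full in $I$ for every positive $e\in\Mult(I)$ lifting a non-zero element of $\beta(A^+)$.

\begin{facts}\label{facts:KK}
Suppose $A$ satisfies the UCT, so that $KK^*_\nuc(A,I)=KK^*(A,I)$ \cite{Ska}, and suppose $\beta$ is large.
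By the Elliott-Kucerovsky theorem \cite{EK,Gab16}, $\beta$ and all homomorphisms lifting it are nuclearly absorbing.
This has the following consequences.
\be
\item
If $\beta$ has a weakly nuclear completely positive contractive lift, and its class in $KK^1(A,I)$ vanishes, then $\beta$ lifts to a weakly nuclear homomorphism \cite{Sch1}.
\item
If $\theta$ is a weakly nuclear homomorphism lifting $\beta$, then every element of $KK(A,I)$ is the class of a Cuntz pair $(\theta',\theta)$, where $\theta'$ is another such homomorphism \cite{Sch2,BG}.
\item
If two weakly nuclear homomorphisms lifting $\beta$ satisfy $[\theta',\theta]=0$, then there are unitaries $u_t\in1+I$ with $u_t\theta(a)u_t^*\to\theta'(a)$ for all $a\in A$.
This is the nuclear case of \cite[Theorem C]{Sza}.
\ee
\end{facts}

\section{The edge ideal}\label{sec:Ideal}

In this section $H$ is admissible, and we drop it from the notation.

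\subsection{Simplicity and comparison}

We begin with weighted graphs.
For a finite non-empty set $F$ of edges with source $v$, put $h_F=\sum_{e\in F}Y_eY_e^*$, and abbreviate $h_e=h_{\{e\}}$.

\begin{lem}\label{lem:Poisson}
Let $m=\sum_{e\in F}\mu(e)$.
The law of $h_F$ with respect to $\delta_v$ has an atom of mass $\max(1-m,0)$ at $0$.
The rest of it is absolutely continuous, with support $[(1-\sqrt m)^2,(1+\sqrt m)^2]$.
\end{lem}
\begin{proof}
The operator $L=\sum_{e\in F}\sqrt{\mu(e)/m}\,\ell(e)\ell(\bar e)$ is an isometry of $p_v\cF$, and
$$
h_F=mp_v+\sqrt m\,(L+L^*)+\sum_{e\in F}\ell(e)\ell(e)^*.
$$
On the vectors $L^n\delta_v$, this is the Jacobi matrix with diagonal $(m,m+1,m+1,\dots)$ and off-diagonal entries $\sqrt m$.
That is the Jacobi matrix of the free Poisson law of rate $m$.
\end{proof}

We use Robert's notion of a selfless $C^*$-probability space $(A,\rho)$ only through two results.
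First, if $\rho$ is faithful, such an $A$ is simple. It is purely infinite when $\rho$ is not a trace, and it has strict comparison with respect to $\rho$ when $\rho$ is a trace \cite[Theorem 3.1]{Rob}.
Second, we have Ozawa's criterion \cite{Oza}.
If $A\subset B(\cH)$ and $\rho$ is a faithful vector state, it suffices to find an isometry $T$ in a norm ultrapower of $B(\cH)$ such that $T+T^*$ lies in the ultrapower of $A$, and $T^*aT=\rho(a)1$ and $\rho(aTT^*a^*)=0$ for all $a\in A$.
For earlier results on semicircular systems, see \cite{HKR}.

\begin{prop}\label{prop:Selfless}
Let $e\neq f$ be edges of a weighted graph with the same source $v$.
The support projection $p$ of $h_e$ lies in $\cS$, and $p\cS p$ is selfless for the state $\rho$ obtained by normalizing $\varphi$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:Poisson}, $p\in C^*(p_v,h_e)$, and $C^*(p,h_e)$ contains a Haar unitary $u$ of $(p\cS p,\rho)$.
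The modular group fixes $h_e$, so $u$ is in the centralizer of $\rho$.
Write $u^k\delta_v=\sum_n\alpha_{k,n}(e\bar e)^n$.
These vectors are orthogonal, with squared norm $m=\|p\delta_v\|^2$, so $\alpha_{k,n}\to0$ as $k\to\infty$.
As $\ell(e)^*\ell(f)=0$, the operator $h_e$ acts in the same way on the paths $(e\bar e)^n$ and $(e\bar e)^nf$.
Thus
$$
u^k\ell(f)=\sum_n\alpha_{k,n}\,\ell((e\bar e)^nf).
$$

The word $\bar ef$ occurs in $(e\bar e)^nf$ only at the end.
Hence, for paths $\sigma,\sigma'$ and $a=\ell(\sigma)\ell(\sigma')^*$, we have
$$
\ell((e\bar e)^nf)^*\,a\,\ell((e\bar e)^{n'}f)=\langle a(e\bar e)^{n'},(e\bar e)^n\rangle\,p_{t(f)}
$$
once $n$ and $n'$ are large.
Such operators $a$ span a dense subspace of $\cT$.
Therefore, for every $a\in\cT$,
$$
\big\|\ell(f)^*u^{-j}au^k\ell(f)-\langle au^k\delta_v,u^j\delta_v\rangle\,p_{t(f)}\big\|\to0\qquad(j,k\to\infty).
$$
Put $L_k=m^{-1/2}u^k\ell(f)\ell(\bar f)u^{-k}$.
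These are isometries of $p\cF$ with orthogonal ranges, and for $a\in p\cS p$ we get $\|L_j^*aL_k-\rho(au^{k-j})u^{j-k}\|\to0$.
Also $\rho(au^k)\to0$ as $|k|\to\infty$.
So we can choose sets $Z_n$ of $n$ large, widely spaced integers such that the isometries $T_n=n^{-1/2}\sum_{k\in Z_n}L_k$ satisfy $T_n^*aT_n\to\rho(a)p$ for all $a\in p\cS p$, and $T_n^*\to0$ strongly.
Finally,
$$
\frac{1}{\sqrt{nm\mu(f)}}\sum_{k\in Z_n}u^k(h_f-\mu(f))u^{-k}=T_n+T_n^*+O(n^{-1/2}),
$$
because the positive contractions $u^k\ell(f)\ell(f)^*u^{-k}$ are mutually orthogonal.
Ozawa's criterion applies to $T=(T_n)$.
\end{proof}

For vertex weightings, simplicity and parts (2) and (3) of the next theorem are due to Hartglass \cite{Har17}.

\begin{thm}\label{thm:Ideal}
Let $H$ be an admissible edge space.
\be
\item
$\cI$ is simple.
If $H$ is not tracial, $\cI$ is purely infinite.
If $H$ is tracial, each simple corner has strict comparison with respect to its canonical trace.
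\item
$p_v\in\cI$ if and only if $v\in V_+$, and $p_v\cI p_v$ is unital if and only if $v\notin V_0$.
\item
The inclusion $C_0(V_+)\hookrightarrow\cI$ is a $KK$-equivalence.
\ee
\end{thm}
\begin{proof}
(1) Suppose first that $H$ comes from a weighted graph.
If $e\neq f$ have the same source, Proposition \ref{prop:Selfless} shows that $Y_e$ and $Y_f$ each generate a simple ideal.
The two ideals coincide, since $h_eh_f\neq0$.
Also $Y_e$ and $Y_{\bar e}$ generate the same ideal.
By admissibility, all edges generate the same simple ideal, which is $\cI$.
In the tracial case, the corner in Proposition \ref{prop:Selfless} has strict comparison, and so do the Morita equivalent corners.
Otherwise there is a loop $e_1\cdots e_n$ of weight different from $1$ with $e_1=e$ and $e_n=\bar e$.
Then $Y_{e_1}\cdots Y_{e_n}\in p\cS p$ is not fixed by the modular group, so $\rho$ is not a trace, and $\cI$ is purely infinite.

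In general, choose increasing finite dimensional admissible edge spaces $H^{(n)}\subset H$, over finite sets of vertices, whose union is a core for $S$.
Each comes from a finite weighted graph, and $\cI(H)$ is the inductive limit of the $\cI(H^{(n)})$.
If all $H^{(n)}$ are tracial, then so is $H$, and this case has been treated.
Otherwise $\cI(H)$ is an inductive limit of purely infinite simple algebras.

(2) Suppose $v$ has finite valence, and let $F$ be the set of edges leaving $v$ in $H^{(n)}$ for large $n$.
Since $\cI$ is the closed span of the non-empty products of the $Y(\xi)$, the algebra $p_v\cI p_v$ is the hereditary subalgebra of $\cS$ generated by $h_F$.
The vector $\delta_v$ is separating for $p_v\cM p_v$.
So by Lemma \ref{lem:Poisson}, this subalgebra contains $p_v$ exactly when $\deg(v)>1$, and it is unital exactly when $\deg(v)\neq1$.

If $v$ has infinite valence, its weighted degrees $m_n$ in $H^{(n)}$ increase to $\deg(v)$ without reaching it.
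If $\deg(v)>1$, then $p_v\in\cI(H^{(n)})$ for large $n$.
Otherwise the units $q_n$ of the algebras $p_v\cI(H^{(n)})p_v$ satisfy $\langle q_n\delta_v,\delta_v\rangle=m_n$.
They do not stabilize, so $p_v\cI p_v$ is not unital.

(3) By (2), $\cS/\cI=C_0(V\setminus V_+)$, and this extension splits.
Compare it with the corresponding splitting of $C_0(V)$, and use Facts \ref{facts:Fock}(1).
\end{proof}

\subsection{The von Neumann completion}

\begin{prop}\label{prop:Factor}
$\cR$ is a non-injective factor.
\end{prop}
\begin{proof}
For a finite graph this follows from Facts \ref{facts:Fock}(5), since $\cI$ has no characters.
For an infinite graph, $\cR$ is generated by the increasing family of factors of the finite admissible subgraphs, and there are $\varphi$-preserving expectations onto them.
So $\cR$ is again a non-injective factor.

Otherwise, write $H=H^{\rm p}\oplus H^{\rm c}$, where $\Delta$ has pure point spectrum on $H^{\rm p}$ and continuous spectrum on $H^{\rm c}\neq0$.
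A central element $z\in\cM$ is fixed by the modular group, so $z\in\cM(H^{\rm p})$ by Facts \ref{facts:Fock}(2).
Choose a non-zero $\xi\in H^{\rm c}_{vw}$ in the domain of $S$.
Applying $zY(\xi)=Y(\xi)z$ to $\delta_w$ gives $z\delta_v\otimes\xi=\xi\otimes z\delta_w$.
Comparing first letters, we get $z\delta_v=c\delta_v$ for a scalar $c$.
Thus $(z-c)Y(\xi)=0$, and $(z-c)\cI=0$ by simplicity.
So $\cR$ is a factor.

Some $H^{[n]}\cap H_{vw}$ contains an infinite orthonormal sequence $(\xi_i)$. Put $Y_i=Y(\xi_i)$.
The numbers $\langle Y_iJY_iJ\Omega,\Omega\rangle=c_vc_w\langle\Delta^{1/2}\xi_i,\xi_i\rangle$ are bounded below by a positive constant.
However, $\|\sum_{i\leq r}Y_i\otimes JY_iJ\|_{\min}=O(\sqrt r)$, since $S$ is bounded on $H^{[n]}$.
So $\cR$ is not injective.
\end{proof}

\begin{prop}\label{prop:ApproxInner}
An approximately inner automorphism $\Theta$ of a simple corner $A=p\cS p$ is implemented by a unitary of $M=p\cM p$.
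\end{prop}
\begin{proof}
Left and right creation operators commute with each other, and they commute with each other's adjoints up to finite rank.
Since $\cT$ is nuclear, the product map on $\cS\odot J\cS J$ is continuous for the minimal norm modulo the compact operators.
The same holds for $A\odot JAJ$ acting on $L^2(M)=pJpJ\cF$.

By Proposition \ref{prop:Factor}, the algebra $C^*(A,JAJ)$ is irreducible on $L^2(M)$.
If it contained no non-zero compact operator, two applications of Facts \ref{facts:Exact}(1) would show that $M$ is injective.
Hence it contains all the compact operators.
Since $\Theta$ is a pointwise limit of inner automorphisms, $aJbJ\mapsto\Theta(a)JbJ$ defines an automorphism of $C^*(A,JAJ)$.
It preserves the minimal ideal, so it is implemented by a unitary.
This unitary commutes with $JAJ$, and so it lies in $M$.
\end{proof}

\section{Entropy and nuclearity at infinity}\label{sec:Entropy}

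From now on, $C$ is the full group $C^*$-algebra of $\F_\infty$.
For a von Neumann algebra $M$, an \underline{$M-C$ bimodule} is a Hilbert space with commuting unital representations of $M$ and $C$, the first of which is normal.
We write $M\otimes_\nor C$ for the completion of $M\odot C$ in the norm defined by all these bimodules.
For a $C^*$-algebra $A$, put
$$
\cJ(A)=\ker(A\otimes_{\max}C\to A\otimes_{\min}C).
$$

\begin{defn}\label{defn:NAI}
Let $M$ have separable predual, and let $A\subset M$ be a separable, exact, unital, weakly dense $C^*$-subalgebra.
We say $A$ is \underline{nuclear at infinity} in $M$ if the following hold.
\begin{enumerate}[(N1)]
\item
There are completely positive contractions $T_n:M\to A$, each continuous from the strong topology on bounded sets to the norm topology, such that $T_n(a)\to a$ in norm for $a\in A$, and $T_n(x)\to x$ strongly for $x\in M$.
\item
If $j\in\cJ(A)$ and $(x_k)$ is a bounded sequence in $M$ converging strongly to $0$, then $\|x_kj\|\to0$ in $M\otimes_\nor C$.
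\end{enumerate}
\end{defn}

The goal of this section is the following theorem.

\begin{thm}\label{thm:NAI}
For every edge space $H$ and every non-zero projection $p\in\cS(H)$, the algebra $p\cS(H)p$ is nuclear at infinity in $p\cM(H)p$.
\end{thm}

\subsection{Fisher information}

Consider the algebras
$$
N=\cM(H)\ \subset\ P=\cM(H\oplus H)\ \subset\ \widetilde P=\cM(H\oplus H\oplus H),
$$
with $\varphi$-preserving expectations $E_N:P\to N$ and $E:\widetilde P\to P$.
Rotating the second and third copies of $H$ through the angle $\theta$ gives an automorphism $\alpha_\theta$ of $\widetilde P$ which fixes $N$ pointwise.
Let $\Pi_n$ project onto the words of $P$ with $n$ letters from the second copy.
The maps
$$
R_t=E\circ\alpha_{\pm\theta}|_P=\sum_{n\geq0}e^{-nt}\Pi_n\qquad(\cos\theta=e^{-t},\ t>0)
$$
form the free Ornstein-Uhlenbeck semigroup relative to $N$.
We use the same symbols for the amplifications of these maps to matrices, and $\varphi$ also denotes $\tr\otimes\varphi$, with $\tr$ normalized.

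\begin{defn}
Let $\rho$ be a normal positive functional on $M_m(\widetilde P)$.
For $0<\lambda<1$, define a Hilbert seminorm by
$$
\|x\|_{\rho,\lambda}^2=\lambda\,\rho E(x^*x)+(1-\lambda)\,\rho E(xx^*).
$$
Let $q_\lambda(\rho)\in[0,\infty]$ be the norm of the functional $\rho|_{\ker E}$ for this seminorm.
The \underline{Fisher information} of $\rho$ is
$$
\gamma(\rho)=\int_0^1(1-\lambda)\,q_\lambda(\rho)^2\,d\lambda.
$$
\end{defn}

Since $\varphi$ vanishes on $\ker E$, we have $\gamma(\rho+\e\varphi)\leq\gamma(\rho)$ for $\e>0$.

Let $y=\sum_{i=1}^ma_i\otimes c_i\in N\odot C$ with $\sum_ic_i^*c_i=1$, and let $a$ be the row $(a_1,\dots,a_m)$.
To a vector functional $F$ of a $\widetilde P-C$ bimodule, we associate three positive functionals:
\begin{equation}\label{eq:Three}
\rho(x)=F(x\otimes1),\qquad
\brho([x_{ij}])=\sum_{i,j}F(x_{ij}\otimes c_i^*c_j),\qquad
\rho^y(x)=F(y^*xy)=\brho(a^*xa).
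\end{equation}
The next lemma is where the minimal tensor norm enters.

\begin{lem}\label{lem:Fisher}
If $\gamma(\brho)<\infty$, then $\gamma(\rho)\leq\gamma(\brho)$, and
$$
\gamma(\rho^y)^{1/2}\leq\|y\|_{\min}\,\gamma(\rho)^{1/2}+\|a\|\,\big(\gamma(\brho)-\gamma(\rho)\big)^{1/2}.
$$
\end{lem}
\begin{proof}
Let $\zeta$ be the GNS vector of $F\circ(E\otimes\id)$.
Let $\cH_1$ be the closed span of the vectors $Wc\zeta$, where $c\in C$ and $W$ is a Wick word whose first letter lies in the third copy of $H$.
Freeness over $\ell^\infty(V)$ identifies the closure of $(\ker E\odot C)\zeta$ with $\bigoplus_v\overline{P\delta_v}\otimes p_v\cH_1$, where $P$ acts on the first factors and $C$ on the second.
Hence
\begin{equation}\label{eq:Coarse}
\|yx'\zeta\|\leq\|y\|_{\min}\|x'\zeta\|\qquad(x'\in\ker E).
\end{equation}

Fix $\lambda$ with $q_\lambda(\brho)<\infty$.
The map $x'\mapsto x'\otimes1_m$ is an isometry from $\|\cdot\|_{\rho,\lambda}$ to $\|\cdot\|_{\brho,\lambda}$, and $\brho(x'\otimes1_m)=\rho(x')$.
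Represent $\brho$ by a vector $\mathbf X$ in the Hilbert space completion of $M_m(\ker E)$.
Its projection $X$ onto the closure of $\ker E\otimes1_m$ represents $\rho$.
Thus
$$
\|X\|=q_\lambda(\rho)\qquad\text{and}\qquad\|\mathbf X-X\|^2=q_\lambda(\brho)^2-q_\lambda(\rho)^2.
$$
Let $x\in\ker E$ and $z=a^*xa\in M_m(\ker E)$.
As $E$ is $N$-bimodular, $\|z\|_{\brho,\lambda}\leq\|a\|\,\|x\|_{\rho^y,\lambda}$.
For $x'\in\ker E$, expanding the definitions gives
$$
\langle z,x'\otimes1_m\rangle_{\brho,\lambda}
=\lambda\langle xy\zeta,yx'\zeta\rangle+(1-\lambda)\langle yx'^*\zeta,x^*y\zeta\rangle.
$$
By \eqref{eq:Coarse} and the Cauchy-Schwarz inequality, this has modulus at most $\|y\|_{\min}\|x\|_{\rho^y,\lambda}\|x'\|_{\rho,\lambda}$.
Since $\rho^y(x)=\langle z,X\rangle+\langle z,\mathbf X-X\rangle$, we obtain
$$
q_\lambda(\rho^y)\leq\|y\|_{\min}\,q_\lambda(\rho)+\|a\|\,\big(q_\lambda(\brho)^2-q_\lambda(\rho)^2\big)^{1/2}.
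$$
Now integrate, using Minkowski's inequality.
\end{proof}

The following lemma is a discrete de Bruijn identity.

\begin{lem}\label{lem:DeBruijn}
Let $\omega$ be a functional on $M_m(P)$ with $\e\varphi\leq\omega\leq k\varphi$ for some $\e,k>0$, and let $0<t_0<t_1$.
For $r\geq1$, put $h=(t_1-t_0)/r$, $\theta=\arccos(e^{-h})$, and $\Phi_i=R_{t_0+ih}\circ E\circ\alpha_\theta$.
Then
$$
\lim_{r\to\infty}\sum_{i=0}^{r-1}\gamma(\omega\Phi_i)=\Ent(\omega R_{t_0}|\varphi)-\Ent(\omega R_{t_1}|\varphi).
$$
\end{lem}
\begin{proof}
Put $t=t_0+ih$ and $\rho=\omega\Phi_i$.
The restriction of $\rho$ to $M_m(P)$ is $\omega R_{t+h}$, so Facts \ref{facts:Entropy}(3) gives
$$
\Ent(\rho|\rho E)=\Ent(\omega R_t|\varphi)-\Ent(\omega R_{t+h}|\varphi).
$$
It therefore suffices to show that $\Ent(\rho|\rho E)=(1+o(1))\gamma(\rho)$, uniformly in $i$.

In the GNS representation of $\varphi$, write $\varphi_b=\langle\,\cdot\,Jb^*J\Omega,\Omega\rangle$.
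Then $\omega=\varphi_b$ for some $b\in M_m(P)$ with $\e\leq b\leq k$.
Hence $\rho=\varphi_{b'}$ and $\rho E=\varphi_{E(b')}$, where $b'=\alpha_{-\theta}(R_tb)\geq\e$.
We have
$$
\|b'-E(b')\|\leq2\|b'-R_tb\|\leq2\sum_ne^{-nt_0}\|\alpha_{-\theta}(\Pi_nb)-\Pi_nb\|.
$$
Each $\alpha_\theta(\Pi_nb)$ is a trigonometric polynomial in $\theta$.
So by Lemma \ref{lem:Degree} and dominated convergence, the right side tends to $0$ as $r\to\infty$.
Thus $(1-\eta_r)\rho E\leq\rho\leq(1+\eta_r)\rho E$, where $\eta_r\to0$ is independent of $i$.

Apply Facts \ref{facts:Entropy}(4) to $\rho$ and $\rho E$.
Replacing $\rho(x^*x)$ by $\rho E(x^*x)$ changes each supremum by a factor between $1-\eta_r$ and $1+\eta_r$.
After this replacement the supremum is $q_\lambda(\rho)^2$, because $\rho-\rho E$ vanishes on $M_m(P)$, and $M_m(P)$ is orthogonal to $\ker E$ for $\|\cdot\|_{\rho,\lambda}$.
\end{proof}

\subsection{The entropy inequality}

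For a vector $\xi$ in a $P-C$ bimodule, let $\omega_\xi$ be its vector functional on $P$, and put
$$
\cE(\xi)=\Ent(\omega_\xi|\omega_\xi E_N).
$$
This is a lower semicontinuous function of $\xi$.
Call $\xi$ \underline{bounded} if $\omega_\xi\leq k^2\varphi$ for some $k\geq0$, and let $|\xi|$ be the least such $k$.
The bounded vectors form a dense subspace on which $|\cdot|$ is a norm, and each element of $\cW\odot C\subset N\odot C$ acts boundedly for this norm.
By Facts \ref{facts:Entropy},
\begin{equation}\label{eq:Crude}
\cE(\xi)=\Ent(\omega_\xi|\varphi)-\Ent(\omega_\xi E_N|\varphi)\leq2\|\xi\|^2\log|\xi|+1.
\end{equation}

\begin{prop}\label{prop:Entropy}
For each $y\in\cW\odot\C[\F_\infty]$ there is a constant $k_y$ such that
$$
\cE(y\xi)^{1/2}\leq\|y\|_{\min}\,\cE(\xi)^{1/2}+k_y\|\xi\|
$$
for every bounded vector $\xi$ in every $P-C$ bimodule.
\end{prop}
\begin{proof}
Write $y=\sum_{i=1}^ma_i\otimes c_i$, where the $\sqrt m\,c_i$ are distinct group elements.
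Let $\chi$ be the canonical trace of $C$, let $\e>0$, and put $F=\langle\,\cdot\,\xi,\xi\rangle+\e\,\varphi\otimes\chi$.
Define $\omega,\bomega,\omega^y$ from $F$ as in \eqref{eq:Three}.
Each of $\omega$, $\bomega$, and $\omega^y+\e\varphi$ lies between two positive multiples of $\varphi$.
For such a functional $\psi$, write $\cE(\psi)=\Ent(\psi|\varphi)-\Ent(\psi E_N|\varphi)$.

The maps $\Phi_i$ of Lemma \ref{lem:DeBruijn} preserve $\varphi$ and are $N$-bimodular.
So the three functionals associated to $F\circ(\Phi_i\otimes\id)$ are $\omega\Phi_i$, $\bomega\Phi_i$, and $\omega^y\Phi_i$.
Apply Lemma \ref{lem:Fisher} to each $i$, and use $\gamma((\omega^y+\e\varphi)\Phi_i)\leq\gamma(\omega^y\Phi_i)$.
Sum over $i$ by Minkowski's inequality, and let $r\to\infty$.
Then let $t_0\to0$ and $t_1\to\infty$.
Since $\psi R_{t_0}\to\psi$ and $\psi R_{t_1}\to\psi E_N$ in norm, Lemma \ref{lem:DeBruijn} and Facts \ref{facts:Entropy}(2) give
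$$
\cE(\omega^y+\e\varphi)^{1/2}\leq\|y\|_{\min}\,\cE(\omega)^{1/2}+\|a\|\,\big(\cE(\bomega)-\cE(\omega)\big)^{1/2}.
$$

We have $\bomega\leq m^2\tr\otimes\omega$.
Applying Facts \ref{facts:Entropy}(3) to the expectation $\tr\otimes\id$, we get
$$
\cE(\bomega)-\cE(\omega)=\Ent(\bomega|\tr\otimes\omega)-\Ent(\bomega E_N|\tr\otimes\omega E_N)\leq2\,\omega(1)\log m.
$$
Letting $\e\to0$ proves the proposition with $k_y=\|a\|\sqrt{2\log m}$.
\end{proof}

When $\|y\|_{\min}$ is small, we can iterate this inequality until the entropy of the initial vector no longer matters.

\begin{prop}\label{prop:Uniform}
Let $0<\e<1$ and $g(t)=\max(t-\e,0)$.
Suppose $y\in\cW\odot\C[\F_\infty]$ satisfies $0\leq y\leq1$ in $N\otimes_\nor C$, and $\|y\|_{\min}\leq\e^3$.
Then there is a constant $L$ such that $\cE(g(y)\xi)\leq L$ for every unit vector $\xi$ in every $P-C$ bimodule.
\end{prop}
\begin{proof}
By lower semicontinuity, we may assume $\xi$ is bounded.
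On $[0,1]$, the function $g_n(t)=t^{-n}g(t)$ is bounded by $\e^{-n}$ and has Lipschitz constant at most $(n+1)\e^{-n}$.
Let $f_n$ be its Bernstein polynomial of degree $d_n=\lceil n^2(n+1)^2\e^{-2n}\rceil$.
Then $\|f_n-g_n\|_\infty\leq1/n$ and $\|f_n\|_\infty\leq\e^{-n}$, and the absolute values of the coefficients of $f_n$ have sum at most $3^{d_n}\e^{-n}$.

Put $\xi_n=f_n(y)\xi$.
Then $\|\xi_n\|\leq\e^{-n}$ and $|\xi_n|\leq e^{O(d_n)}$, so $\cE(\xi_n)=O(n^4\e^{-4n})$ by \eqref{eq:Crude}.
The implied constants may depend on $\xi$.
Also $y^n\xi_n\to g(y)\xi$, and $\|y^{n-i}\xi_n\|\leq2\e^{-i}$ for $0\leq i\leq n$.
Applying Proposition \ref{prop:Entropy} $n$ times gives
$$
\cE(y^n\xi_n)^{1/2}\leq\e^{3n}\cE(\xi_n)^{1/2}+k_y\sum_{i=1}^n\e^{3(i-1)}\|y^{n-i}\xi_n\|
\leq O(n^2\e^n)+\frac{2k_y}{\e(1-\e^2)}.
$$
The first term tends to $0$, and the second does not depend on $\xi$.
Lower semicontinuity finishes the proof.
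\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NAI}]
After conjugating by a unitary, we may assume $p\leq q$, where $q$ is a finite sum of vertex projections.
Let $s_n$ be $1-1/n$ times the projection onto $H^{[n]}$.
The isometry $\xi\mapsto s_n\xi\oplus(1-s_n^2)^{1/2}\xi$ extends to a unitary of the edge space $H\oplus H$.
So it induces an embedding $\iota_n:N\to P$ whose range is the image of a normal conditional expectation.
We have $\iota_n(a)\to a$ in norm for $a\in\cS(H)$.
Put $T_n=E_N\circ\iota_n$.

The map $T_n$ is the sum over $k$ of $(1-1/n)^k$ times the projection onto the words of length $k$ in $H^{[n]}$.
This series converges in norm by Lemma \ref{lem:Degree}.
As $S$ is bounded on $H^{[n]}$, the Wick formula shows that each term maps $qNq$ into $\cS(H)$, and that it is bounded there by a multiple of $\|x\Omega\|$.
Also $T_n(x)\Omega\to x\Omega$ for $x\in N$.
Thus the maps $pT_n(\,\cdot\,)p$ satisfy (N1).

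For (N2), we may assume $0\leq j\leq1$. Let $0<\e<1$.
Choose $y\in\cW\odot\C[\F_\infty]$ with $0\leq y\leq1$ and $\|y-j\|<\e^3$ in $(\cS(H)+\C1)\otimes_{\max}C$.
Then $\|y\|_{\min}<\e^3$.
Let $g$ and $L$ be as in Proposition \ref{prop:Uniform}.
Since $\|g(y)-j\|<2\e$, we can fix $n$ with $\|(\iota_n\otimes\id)(j)-g(y)\|<3\e$ in $P\otimes_\nor C$.

Let $\xi$ be a unit vector in a $pNp-C$ bimodule.
Induce this bimodule to $N$, and then along the expectation $P\to\iota_n(N)$.
This embeds it in a $P-C$ bimodule, in such a way that $x\in pNp$ acts as $\iota_n(x)$.
Put $\omega=\omega_{g(y)\xi}$ and $z=\iota_n(x^*x)$, where $\|x\|\leq1$.
Then
$$
\|xj\xi\|\leq\omega(z)^{1/2}+3\e\qquad\text{and}\qquad\omega E_N(z)\leq\|T_n(x^*x)\|.
$$
Monotonicity of relative entropy for the two-outcome measurement $\{z,1-z\}$ gives
$$
L\geq\Ent(\omega|\omega E_N)\geq\omega(z)\log\frac1{\omega E_N(z)}-1.
$$
Taking the supremum over all $\xi$, we get, whenever $\|T_n(x^*x)\|<1$,
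$$
\|xj\|\leq\left(\frac{L+1}{\log(1/\|T_n(x^*x)\|)}\right)^{1/2}+3\e .
$$
If contractions $x_k$ tend strongly to $0$, then $\|T_n(x_k^*x_k)\|\to0$, so $\limsup_k\|x_kj\|\leq3\e$.
\end{proof}

\section{Conjugating weakly dense subalgebras}\label{sec:Conjugacy}

This section is independent of the semicircular construction.

\subsection{An ideal which depends only on the von Neumann algebra}

Suppose $A$ is nuclear at infinity in $M$.
By Stinespring's theorem, the maps in (N1) give contractions $T_n\otimes\id:M\otimes_\nor C\to A\otimes_{\max}C$.
They converge to the identity on $A\otimes_{\max}C$, so we may regard this algebra as a subalgebra of $M\otimes_\nor C$.

\begin{prop}\label{prop:Intrinsic}
Let $A$ and $B$ be nuclear at infinity in $M$.
\be
\item
$\cJ(A)$ is an ideal of $M\otimes_\nor C$, and $\cJ(A)=\cJ(B)$.
\item
If a representation $\pi$ of $A$ is disjoint from the inclusion $A\subset M$, then $\pi(A)''$ is injective.
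\ee
\end{prop}
\begin{proof}
(1) By Kaplansky's density theorem and (N2), $M\cJ(A)\subset\cJ(A)$.
So $\cJ(A)$ is an ideal.
By (N2) again, the extension to $M\otimes_\nor C$ of a non-degenerate representation of $\cJ(A)$ is normal on $M$.

Extend in this way a faithful non-degenerate representation of $\cJ(A)/(\cJ(A)\cap\cJ(B))$.
The extension kills $\cJ(B)$, so it is continuous for the minimal norm on $B\odot C$.
By normality and Facts \ref{facts:Exact}(1), it is continuous for the minimal norm on $M\odot C$.
Hence it kills $\cJ(A)$.
Thus $\cJ(A)\subset\cJ(B)$, and equality follows by symmetry.

(2) Let $\rho:C\to\pi(A)'$ be a unital homomorphism.
On the essential subspace of $(\pi\times\rho)(\cJ(A))$, the representation $\pi$ extends normally to $M$.
By disjointness, this subspace is zero.
So $\pi\times\rho$ is continuous for the minimal norm, and by exactness it descends to $A\otimes_{\min}\rho(C)$.
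Every finite subset of $\pi(A)'$ lies in the range of some $\rho$.
By Facts \ref{facts:Exact}(1), the product map on $\pi(A)''\odot\pi(A)'$ is continuous for the minimal norm, which means that $\pi(A)''$ is injective.
\end{proof}

A completely positive map $\psi:A\to B_\infty$ induces a completely positive map
$$
\widehat\psi:A\otimes_{\max}C\to B_\infty\otimes_{\max}C\to(B\otimes_{\max}C)_\infty.
$$

\begin{lem}\label{lem:Nuclear}
If $A$ is unital and exact, and $\widehat\psi$ vanishes on $\cJ(A)$, then $\psi$ is nuclear.
\end{lem}
\begin{proof}
Let $a_1=1,a_2,\dots,a_m\in A$ be self-adjoint, and represent $\psi(a_i)$ by a self-adjoint sequence $(b_{i,n})_n$.
By Facts \ref{facts:Exact}(2), it suffices to show that the distance from $(b_{i,n})_i$ to the convex cone
$$
\{(\nu(a_i))_i\mid\nu:A\to B\text{ is nuclear and completely positive}\}
$$
tends to $0$.
Suppose it exceeds $\e>0$ for all $n$ in an infinite set $Z$.
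For $n\in Z$, the Hahn-Banach theorem gives hermitian functionals $f_{i,n}$ with $\sum_i\|f_{i,n}\|\leq1$ and $\sum_if_{i,n}(b_{i,n})>\e$, such that $\sum_if_{i,n}(\nu(a_i))\leq0$ for all such $\nu$.
Let $(\pi_n,\xi_n)$ be the GNS representation of $\sum_i|f_{i,n}|$.
Then $f_{i,n}=\langle\pi_n(\,\cdot\,)c_{i,n}\xi_n,\xi_n\rangle$ for self-adjoint contractions $c_{i,n}\in\pi_n(B)'$.
Let $c_i\in C$ be the real part of the $i$th generator, and choose unital homomorphisms $\rho_n:C\to\pi_n(B)'$ with $\rho_n(c_i)=c_{i,n}$.
Put $y=\sum_ia_i\otimes c_i$.

Represent $A$ faithfully.
The value of $(\id\otimes\rho_n)(y)$ at a vector $\sum_k\zeta_k\otimes\pi_n(b_k)\xi_n$ is $\sum_if_{i,n}(\nu(a_i))$, where $\nu(a)=\sum_{k,l}\langle a\zeta_k,\zeta_l\rangle b_l^*b_k$ factors through a matrix algebra.
So $(\id\otimes\rho_n)(y)\leq0$ in the minimal tensor product.
Let $C_0=\bigcap_{n\in Z}\ker\rho_n$.
By exactness, the positive part $y_+\in A\otimes_{\max}C$ lies in $\cJ(A)+\overline{A\odot C_0}$.

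A limit along an ultrafilter on $Z$ of the functionals $\langle(\pi_n\times\rho_n)(\,\cdot\,)\xi_n,\xi_n\rangle$ defines a positive functional $F$ on $(B\otimes_{\max}C)_\infty$.
The composite $F\widehat\psi$ kills both $\cJ(A)$ and $A\odot C_0$.
Hence $\e\leq F\widehat\psi(y)\leq F\widehat\psi(y_+)=0$, a contradiction.
\end{proof}

\subsection{Regular lifts}

For the rest of this section, $A$, $B$, $M$, and $\kappa$ are as in Theorem \ref{thm:C}, and $\cJ=\cJ(A)=\cJ(B)$.
We identify each algebra with the upper left corner of its $2\times2$ matrices.
Let $\cN\subset M_2(B)_\infty$ consist of the classes of sequences which converge $*$-strongly in $M_2(M)$.
By Kaplansky's density theorem, taking limits gives an extension
$$
0\longrightarrow\cN_0\longrightarrow\cN\longrightarrow M_2(M)\longrightarrow0.
$$
The ideal $\cN_0$ is hereditary in $M_2(B)_\infty$.
By (N2), $\cN_0\cJ=0$ in $M_2(B\otimes_{\max}C)_\infty$, where $\cJ$ is embedded as constant sequences.

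\begin{defn}
A \underline{regular lift} is a completely positive contraction $\theta:A\to\cN$ which lifts the inclusion $A\subset M$ and satisfies $\widehat\theta(j)=j$ for all $j\in\cJ$.
\end{defn}

The maps $T_n:M\to B$ of (N1) define a regular lift $\sigma=(T_n|_A)_n$.
Indeed, $\cJ\subset B\otimes_{\max}C$ by Proposition \ref{prop:Intrinsic}, and $T_n\otimes\id$ converges to the identity there.
If $\theta$ is any regular lift and $x\in\cN_0$, then $x^*\widehat\theta(\cJ)x=0$.
By Lemma \ref{lem:Nuclear}, $x^*\theta(\,\cdot\,)x$ is nuclear as a map into $M_2(B)_\infty$, and hence as a map into the hereditary subalgebra $\cN_0$.

\begin{lem}\label{lem:Large}
Fix a countable subset of $\cN$ and a non-empty finite set of regular lifts.
There is a separable unital $C^*$-subalgebra $Q\subset\cN$, containing the subset and the ranges of the lifts, such that $I=Q\cap\cN_0$ has the following properties.
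It is stable, the map $Q\to\Mult(I)$ is injective, the given lifts are weakly nuclear as maps into $\Mult(I)$, and the homomorphism $\beta:A\to Q/I\subset\Mult(I)/I$ which they induce is large.
\end{lem}
\begin{proof}
We first show that in $\cN$,
\begin{equation}\label{eq:Compare}
x\precsim e\quad\text{for all positive }x\in\cN_0\text{ and all positive }e\notin\cN_0.
\end{equation}
Choose positive representatives $(x_n)$ and $(e_n)$, and $\eta>0$ such that $f_n=(e_n-\eta)_+$ has a non-zero limit. Let $\e>0$.
It suffices to find $r_n\to0$ $*$-strongly such that, for large $n$, $r_n^*r_n=(x_n-\e)_+$ and $r_nr_n^*$ lies in the hereditary subalgebra generated by $f_n$.
In the finite case, the trace of the support of $(x_n-\e/2)_+$ tends to $0$, while that of the support of $f_n$ stays away from $0$.
So strict comparison gives $r_n$, and $\|r_n\|_2\to0$.
In the purely infinite case, each of these hereditary subalgebras contains arbitrarily many orthogonal non-zero projections.
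So we can choose non-zero projections $g_n$ in them which tend strongly to $0$.
Since $x_n\precsim g_n$, we can take $r_n=g_nr_n$.

Starting from a separable subalgebra which meets $\cN_0$, adjoin witnesses for \eqref{eq:Compare} and for the nuclearity of the maps $x^*\theta(\,\cdot\,)x$, for countable dense sets of $x$ and $e$.
Repeating this countably often, we get $Q$ in which \eqref{eq:Compare} holds and for which the lifts are weakly nuclear.

Let $e\in Q\setminus I$ be positive.
By \eqref{eq:Compare}, $\overline{eIe}$ is full in $I$. In particular, $Q\to\Mult(I)$ is injective.
Given a positive $x\in\overline{eIe}$ and $\e>0$, put $g=(1-x/\e)_+$.
Then $geg\notin I$, so $x\precsim geg$.
For suitable $z\in Q$ and large $k$, the element $r=(geg)^{1/2}zx^{1/k}\in\overline{eIe}$ satisfies $\|r^*r-x\|<\e$ and $\|xr\|\leq\e\|r\|$.
By the Hjelmborg-R\o rdam criterion \cite{HR}, $\overline{eIe}$ is stable.
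Taking $e=1$ shows that $I$ is stable.
Finally, $A$ lies in a proper corner of $M_2(M)$, so $\beta$ is injective on $A^+$.
\end{proof}

We regard $\kappa$ as a map into $K_0(\cN)$ through the constant sequences.
A \underline{unital regular lift} will mean a regular lift which is a homomorphism with $\theta(1)=1_B$.
It takes values in $B_\infty$.

\begin{prop}\label{prop:Lifts}
\mbox{}
\be
\item
Two unital regular lifts which induce the same map $K_0(A)\to K_0(\cN)$ are approximately unitarily equivalent by unitaries of $B_\infty$ lying in $1_B+\cN_0$.
\item
There is a unital regular lift inducing $\kappa$.
\ee
\end{prop}
\begin{proof}
By the UCT, $KK^i(A,I)=\Hom(K_0(A),K_i(I))$ for every separable $I$.

(1) Let $\theta,\theta'$ be the lifts.
Since $K_1(M)=0$, the map $K_0(\cN_0)\to K_0(\cN)$ is injective.
So the pair $(\theta',\theta)$ induces the zero map $K_0(A)\to K_0(\cN_0)$.
As $K_0(A)$ is countable, we can choose $Q$ in Lemma \ref{lem:Large} so that it induces the zero map into $K_0(I)$.
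Then $[\theta',\theta]=0$, and Facts \ref{facts:KK}(3) gives unitaries $u_t\in1+I$ which asymptotically conjugate $\theta$ to $\theta'$.
They asymptotically commute with $1_B$, so we may take the polar parts of $1_Bu_t1_B$.

(2) The group $K_0(M)$ is $\R$ in the finite case and $0$ in the infinite case.
So by hypothesis, $\kappa$ lifts the map $K_0(A)\to K_0(M)$.
Apply Lemma \ref{lem:Large} to $\sigma$, with $Q\supset M_2(B)$ large enough that $\kappa:K_0(A)\to K_0(Q)$ lifts $K_0(\beta):K_0(A)\to K_0(Q/I)$.
Then the exponential map of $\beta$ vanishes, and hence so does its class in $KK^1(A,I)$.
By Facts \ref{facts:KK}(1), $\beta$ lifts to a weakly nuclear homomorphism $\theta_0$, which necessarily takes values in $Q$.
Since $K_0(A)$ is free, $\kappa-K_0(\theta_0)$ factors through $K_0(I)$.
By Facts \ref{facts:KK}(2), there is a weakly nuclear homomorphism $\theta:A\to Q$ which lifts $\beta$ and induces $\kappa$.

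For $j\in\cJ$, the element $b=\widehat\theta(j)-j=\widehat\theta(j)-\widehat\sigma(j)$ lies in the closed span of $IC$.
For $x\in I$, we have $x^*\widehat\theta(j)x=0$ by weak nuclearity, and $x^*jx=0$ by (N2).
Letting $x$ run through an approximate unit gives $b=0$.
So $\theta$ is regular.

The projections $\theta(1)$ and $1_B$ agree modulo $\cN_0$ and have the same class in $K_0(\cN)$.
The argument for (1), with $\C$ in place of $A$, conjugates $\theta(1)$ arbitrarily close to $1_B$ by a unitary in $1+\cN_0$.
A further small unitary in $1+\cN_0$ conjugates it onto $1_B$.
Such conjugations preserve regularity, because $\cN_0\cJ=0$.
\end{proof}

\subsection{Intertwining}

In an infinite factor, a strong limit of unitaries may be a proper isometry.
We therefore allow isometries until the last step.
Fix a separating vector $\Omega$ for $M$.

\begin{defn}
A \underline{spatial morphism} from $A$ to $B$ is a pair $(\theta,w)$, where $\theta:A\to B$ is a unital homomorphism and $w\in M$ is an isometry, such that
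$$
\theta(a)w=wa\quad(a\in A)\qquad\text{and}\qquad(\theta\otimes\id)(j)=wjw^*\quad(j\in\cJ).
$$
\end{defn}

Since $\cJ$ is an ideal of $M\otimes_\nor C$, spatial morphisms compose by $(\theta',w')(\theta,w)=(\theta'\theta,w'w)$.
The \underline{conjugate} of $(\theta,w)$ by a unitary $u\in B$ is $(\Ad u\circ\theta,uw)$.

\begin{lem}\label{lem:Spatial}
\mbox{}
\be
\item
There is a spatial morphism $(\Theta,w)$ with $K_0(\Theta)=\kappa$.
\item
If $(\theta_1,w_1)$ and $(\theta_2,w_2)$ induce the same map on $K_0$, then there are unitaries $u_n\in B$ with $u_n\theta_1(a)u_n^*\to\theta_2(a)$ in norm for all $a\in A$, and $u_nw_1\to w_2$ strongly.
\ee
\end{lem}
\begin{proof}
(1) We use intertwining through reparametrizations, as in \cite{Gab20}.
Let $\theta$ be given by Proposition \ref{prop:Lifts}(2), and represent it by functions $\theta_n:A\to B$.
Reparametrizing by a sequence of indices tending to infinity gives another unital regular lift inducing $\kappa$.
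Hence, for every finite $F\subset A$ and $\e>0$, and all sufficiently large $m$ and $n$, there is a unitary $u\in B$ with
$$
\|u\theta_m(a)u^*-\theta_n(a)\|<\e\quad(a\in F)\qquad\text{and}\qquad\|u\Omega-\Omega\|<\e.
$$
Otherwise two reparametrizations would violate Proposition \ref{prop:Lifts}(1).

Apply this with $\e=2^{-k}$ and increasing finite sets with dense union.
We get indices $n_1<n_2<\cdots$ and unitaries $u_k$ approximately conjugating $\theta_{n_{k+1}}$ to $\theta_{n_k}$.
The products $v_k=u_1\cdots u_{k-1}$ converge strongly to an isometry $w$, and $v_k\theta_{n_k}(a)v_k^*$ converges in norm for a dense set of $a$.
So the homomorphism $\Theta=(\Ad v_k\circ\theta_{n_k})_k:A\to B_\infty$ takes values in $B$.
We have $\Theta(a)w=\lim_kv_k\theta_{n_k}(a)=wa$.
By regularity and (N2), $(\Theta\otimes\id)(j)=\lim_kv_kjv_k^*=wjw^*$.
Finally, $K_0(B)\to K_0(B_\infty)$ is injective, so $K_0(\Theta)=\kappa$.

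(2) By the Wold decomposition and Kaplansky's density theorem, there are unitaries $v_{i,n}\in B$ converging strongly to $w_i$.
Then $v_{i,n}^*w_i\to1$ strongly.
With (N2), this shows that $\theta_i'=(\Ad v_{i,n}^*\circ\theta_i)_n$ is a unital regular lift.

The two lifts induce the same map into $K_0(\cN)$.
In the finite case, this is because $(v_{i,n})_n\in\cN$.
In the infinite case, they induce the same map into $K_0(B_\infty)$, and $K_0(\cN)\to K_0(B_\infty)$ is an isomorphism.
Indeed, $K_*(M)=0$, and $\cN_0$ is a full hereditary subalgebra of $M_2(B)_\infty$, since it contains a sequence of non-zero projections.

Given a finite set and a tolerance, Proposition \ref{prop:Lifts}(1) now gives unitaries $r_n\in B$, tending $*$-strongly to $1$, which approximately conjugate $\theta_1'$ to $\theta_2'$.
For large $n$, the unitary $v_{2,n}r_nv_{1,n}^*$ approximately conjugates $\theta_1$ to $\theta_2$, and $v_{2,n}r_nv_{1,n}^*w_1\to w_2$ strongly.
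\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Lemma \ref{lem:Spatial}(1), there are spatial morphisms $A\to B$ and $B\to A$ inducing $\kappa$ and $\kappa^{-1}$.
We run Elliott's two-sided intertwining, using Lemma \ref{lem:Spatial}(2) to compare each composite with $(\id,1)$.
This gives conjugates $(\theta_k,w_k)$ and $(\theta_k',w_k')$ of the two morphisms such that $\theta_k$ converges pointwise to an isomorphism $\Theta:A\to B$ inducing $\kappa$.
When choosing $(\theta'_k,w'_k)$ and then $(\theta_{k+1},w_{k+1})$, we also require
$$
\|w_k'w_k\Omega-\Omega\|<2^{-k}\qquad\text{and}\qquad\|(w_{k+1}w_k'-1)w_k\Omega\|<2^{-k}.
$$
Then $\|w_{k+1}\Omega-w_k\Omega\|<2^{1-k}$, so $w_k$ converges strongly to an isometry $w$ with $\Theta(a)w=wa$.
The projection $ww^*$ commutes with $\Theta(A)=B$, which is weakly dense in the factor $M$.
So $w$ is unitary and $\Theta=\Ad w$.

For uniqueness, note that any unitary $w$ with $wAw^*=B$ defines a spatial morphism $(\Ad w,w)$, and apply Lemma \ref{lem:Spatial}(2).
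\end{proof}

\section{The classification}\label{sec:Classification}

\subsection{Simple corners}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:NAI} and Proposition \ref{prop:Factor}, $A$ and $B$ are nuclear at infinity in the non-injective factors $M$ and $N$.
An isomorphism $\Theta:A\to B$ is a factor representation of $A$ generating $N$.
By Proposition \ref{prop:Intrinsic}(2), it is not disjoint from the inclusion $A\subset M$.
So the two representations are quasi-equivalent, and $\Theta$ extends to an isomorphism $\overline\Theta:M\to N$.
By Proposition \ref{prop:ApproxInner}, the pair $([\overline\Theta],K_0(\Theta))$ depends only on the approximate unitary equivalence class of $\Theta$.

Now fix a pair $([\Phi],\kappa)$.
Since $M\cong N$, the two edge spaces are both tracial or both non-tracial.
By Theorem \ref{thm:Ideal} and Morita invariance, the subalgebras $\Phi(A)$ and $B$ of $N$ satisfy the hypotheses of Theorem \ref{thm:C}.
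The isomorphisms $\Theta$ with $[\overline\Theta]=[\Phi]$ are exactly those of the form $\Ad w\circ\Phi|_A$.
So Theorem \ref{thm:C} says that the pair comes from exactly one class of isomorphisms.
\end{proof}

\begin{proof}[Proof of the Corollary]
If $V$ is a point and $\dim H\geq2$, then $\Tr(\Delta)\geq2$, since $\Delta$ is antiunitarily equivalent to $\Delta^{-1}$.
So $\cS(H)=\cI(H)$, and its $K_0$-group is $\Z[1]$.
This gives (1).
On a principal graph, the Frobenius-Perron condition says that every weighted degree equals the modulus, so $V=V_+$.
The zeroth GJS algebra is $p_\star\cS(\Gamma)p_\star$ \cite[Subsection 5.5]{HP}.
Its $K_0$-group is $\Z[V(\Gamma)]$, with unit $\star$ and trace given by the quantum dimension.
This gives (2).
\end{proof}

\begin{rem}
For finite vertex-weighted graphs, $M$ and $N$ are interpolated free group factors, and these are all isomorphic by \cite{OAI}.
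Granting that theorem, the factors impose no condition on the existence of an isomorphism in this case.
They are still needed to parametrize the isomorphisms.
\end{rem}

\subsection{The non-tracial algebras}

For $v\in V_-$, let $q_v$ be the unit of $p_v\cI p_v$.
Then $p_v-q_v$ spans a one dimensional ideal, and every one dimensional ideal has this form.
Thus
$$
\cS=\cS^\circ\oplus C_0(V_-),\qquad\text{where}\qquad\cS^\circ=\cI+C_0(V_0).
$$
By Theorem \ref{thm:Ideal}(2), $\cS^\circ$ embeds in $\Mult(\cI)$, and $\cI$ is unital exactly when $V$ is finite and $V_0$ is empty.

\begin{rem}
The number $d(H)$ can be read off from the graph.
For $v\in V_-$, the row $(Y_e)_{s(e)=v}$ differs from the isometry $(\ell(e))_{s(e)=v}$ by an operator of norm $\deg(v)^{1/2}<1$.
So it is bounded below, and $[q_v]=\sum_{s(e)=v}[p_{t(e)}]$.
When $\cI$ is unital, we therefore have
$$
d(H)=\gcd\Big\{1+\sum_{v\in V_-}\dim H_{vw}\ \Big|\ w\in V_+\Big\}.
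$$
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The ideal $\cI$ is the intersection of the kernels of the characters of $\cS$, so it is preserved by isomorphisms.
The rank of $K_0(\cI)$ is $|V_+|$, the number of one dimensional ideals is $|V_-|$, and the number of characters vanishing on all those ideals is $|V_0|$.
The number $d(H)$ is an invariant of $\cI$ by definition.
Every non-zero projection $p\in\cI$ is infinite, so $p\cR p\cong\cR$.
By Theorem \ref{thm:A}, $\cR$ is an invariant too.

Conversely, we show that these data determine $\cS^\circ$.
If $\cI$ is unital, then $\cS^\circ=\cI$ is a simple corner.
The pair $(K_0(\cI),[1])$ is determined by $|V_+|$ and $d(H)$, so Theorem \ref{thm:A} applies.

Suppose $\cI$ is not unital.
Since it is purely infinite and simple, it contains a non-zero projection $p$ with $[p]=0$.
By Theorem \ref{thm:A}, $A=p\cI p$ is determined by $\cR$ and $|V_+|$.
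Consider the Hilbert $A$-modules $X_v=p_v\cI p$ and $X_*=\bigoplus_{v\notin V_0}X_v$.
Then
$$
\cS^\circ=\cK\Big(X_*\oplus\bigoplus_{v\in V_0}X_v\Big)+C_0(V_0),
$$
where $C_0(V_0)$ acts diagonally on the $X_v$ and by zero on $X_*$.
A non-unital separable purely infinite simple algebra is stable \cite{Zha}.
Hence $X_v\cong\ell^2(A)$ for $v\in V_0$.
Likewise $X_*\cong\ell^2(A)$ if $V\setminus V_0$ is infinite, and otherwise $X_*$ is finitely generated projective.

The displayed algebra does not change if, for each $v\in V_0$, we move a finitely generated projective summand between $X_v$ and $X_*$.
If $V$ is finite, then $V_0$ is non-empty, and we can arrange $X_*=0$.
If $V$ is infinite, we can arrange $X_*\cong\ell^2(A)$.
In both cases, each $X_v$ with $v\in V_0$ remains isomorphic to $\ell^2(A)$.
So $\cS^\circ$ is determined by $A$, $|V_0|$, and $|V|$.

For finite graphs, Facts \ref{facts:Fock}(5) identifies $\cR$ with $T_G$, whose isomorphism class determines and is determined by $G$.
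Finally, $\cS$ is simple exactly when $V=V_+$, and for a finite graph we then have $d(H)=1$.
\end{proof}

{\footnotesize
\begin{thebibliography}{CGSTW}

\bibitem[AO]{AO} C.~A. Akemann and P.~A. Ostrand, \emph{On a tensor product $C^*$-algebra associated with the free group on two generators}, J. Math. Soc. Japan \textbf{27} (1975).

\bibitem[Ara]{Ara} H.~Araki, \emph{Relative entropy for states of von Neumann algebras II}, Publ. Res. Inst. Math. Sci. \textbf{13} (1977).

\bibitem[BG]{BG} B.~Bouwen and J.~Gabe, \emph{Towards a unified approach for classifying simple nuclear $C^*$-algebras}, arXiv:2412.15968.

\bibitem[BO]{BO} N.~P. Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem[CGSTW]{CGSTW} J.~R. Carri\'on, J.~Gabe, C.~Schafhauser, A.~Tikuisis, and S.~White, \emph{Classifying $*$-homomorphisms I: unital simple nuclear $C^*$-algebras}, arXiv:2307.06480.

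\bibitem[CHV]{CHV} E.~Cs\'oka, V.~Harangi, and B.~Vir\'ag, \emph{Entropy and expansion}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{56} (2020).

\bibitem[Dad]{Dad} M.~Dadarlat, \emph{Quasidiagonal morphisms and homotopy}, J. Funct. Anal. \textbf{151} (1997).

\bibitem[EK]{EK} G.~A. Elliott and D.~Kucerovsky, \emph{An abstract Voiculescu-Brown-Douglas-Fillmore absorption theorem}, Pacific J. Math. \textbf{198} (2001).

\bibitem[ELN]{ELN} G.~A. Elliott, C.~G. Li, and Z.~Niu, \emph{Classification of reduced free products of nuclear $C^*$-algebras}, arXiv:2610.36459.

\bibitem[FKK]{FKK} H.~Futamura, N.~Kataoka, and A.~Kishimoto, \emph{Type III representations and automorphisms of some separable nuclear $C^*$-algebras}, J. Funct. Anal. \textbf{197} (2003).

\bibitem[Gab16]{Gab16} J.~Gabe, \emph{A note on nonunital absorbing extensions}, Pacific J. Math. \textbf{284} (2016).

\bibitem[Gab20]{Gab20} J.~Gabe, \emph{A new proof of Kirchberg's $\mathcal O_2$-stable classification}, J. Reine Angew. Math. \textbf{761} (2020).

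\bibitem[Ger]{Ger} E.~Germain, \emph{$KK$-theory of $C^*$-algebras related to Pimsner algebras}, preprint.

\bibitem[GJS]{GJS} A.~Guionnet, V.~F.~R. Jones, and D.~Shlyakhtenko, \emph{Random matrices, free probability, planar algebras and subfactors}, Quanta of maths, Clay Math. Proc. 11, 2010.

\bibitem[Har13]{Har13} M.~Hartglass, \emph{Free product von Neumann algebras associated to graphs, and Guionnet, Jones, Shlyakhtenko subfactors in infinite depth}, J. Funct. Anal. \textbf{265} (2013).

\bibitem[Har17]{Har17} M.~Hartglass, \emph{Free product $C^*$-algebras associated to graphs, free differentials, and laws of loops}, Canad. J. Math. \textbf{69} (2017), arXiv:1509.02553.

\bibitem[HiP]{HiP} I.~Hirshberg and N.~C. Phillips, \emph{An isomorphism theorem for infinite reduced free products}, arXiv:2602.10220.

\bibitem[HKR]{HKR} B.~Hayes, S.~Kunnawalkam Elayavalli, and L.~Robert, \emph{Selfless reduced free product $C^*$-algebras}, arXiv:2505.13265.

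\bibitem[HN]{HN} M.~Hartglass and B.~Nelson, \emph{Non-tracial free graph von Neumann algebras}, arXiv:1810.01922.

\bibitem[HoR]{HoR} C.~Houdayer and \'E.~Ricard, \emph{Approximation properties and absence of Cartan subalgebra for free Araki-Woods factors}, Adv. Math. \textbf{228} (2011).

\bibitem[HP1]{HP} M.~Hartglass and D.~Penneys, \emph{$C^*$-algebras from planar algebras I: canonical $C^*$-algebras associated to a planar algebra}, arXiv:1401.2485.

\bibitem[HP2]{HP2} M.~Hartglass and D.~Penneys, \emph{$C^*$-algebras from planar algebras II: the Guionnet-Jones-Shlyakhtenko $C^*$-algebras}, arXiv:1401.2486.

\bibitem[HR]{HR} J.~Hjelmborg and M.~R\o rdam, \emph{On stability of $C^*$-algebras}, J. Funct. Anal. \textbf{155} (1998).

\bibitem[HSV]{HSV} C.~Houdayer, D.~Shlyakhtenko, and S.~Vaes, \emph{Classification of a family of non-almost-periodic free Araki-Woods factors}, J. Eur. Math. Soc. \textbf{21} (2019).

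\bibitem[LR]{LR} A.~Lesniewski and M.~B. Ruskai, \emph{Monotone Riemannian metrics and relative entropy on noncommutative probability spaces}, J. Math. Phys. \textbf{40} (1999).

\bibitem[OAI]{OAI} OpenAI, \emph{An isomorphism of the free group factors}, preprint, 2026, github.com/openai/math.

\bibitem[OP]{OP} M.~Ohya and D.~Petz, \emph{Quantum entropy and its use}, Springer, 1993.

\bibitem[Oza]{Oza} N.~Ozawa, \emph{Proximality and selflessness for group $C^*$-algebras}, arXiv:2508.07938.

\bibitem[Pim]{Pim} M.~V. Pimsner, \emph{A class of $C^*$-algebras generalizing both Cuntz-Krieger algebras and crossed products by $\Z$}, Fields Inst. Commun. 12, 1997.

\bibitem[Pop]{Pop} S.~Popa, \emph{On Ozawa's property for free group factors}, Int. Math. Res. Not. (2007).

\bibitem[Rob]{Rob} L.~Robert, \emph{Selfless $C^*$-algebras}, Adv. Math. (2025).

\bibitem[Sch1]{Sch1} C.~Schafhauser, \emph{A new proof of the Tikuisis-White-Winter theorem}, J. Reine Angew. Math. \textbf{759} (2020).

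\bibitem[Sch2]{Sch2} C.~Schafhauser, \emph{Subalgebras of simple AF-algebras}, Ann. of Math. \textbf{192} (2020).

\bibitem[Shl97]{Shl97} D.~Shlyakhtenko, \emph{Free quasi-free states}, Pacific J. Math. \textbf{177} (1997).

\bibitem[Shl99]{Shl99} D.~Shlyakhtenko, \emph{$A$-valued semicircular systems}, J. Funct. Anal. \textbf{166} (1999).

\bibitem[Shl26]{Shl26} D.~Shlyakhtenko, \emph{On the isomorphism of semicircular algebras: free complementation in free group factors}, arXiv:2610.19590.

\bibitem[Ska]{Ska} G.~Skandalis, \emph{Une notion de nucl\'earit\'e en $K$-th\'eorie (d'apr\`es J.~Cuntz)}, $K$-Theory \textbf{1} (1988).

\bibitem[Sza]{Sza} G.~Szab\'o, \emph{The uniqueness theorem for Kasparov theory}, arXiv:2601.23029.

\bibitem[Voi]{Voi} D.~Voiculescu, \emph{Symmetries of some reduced free product $C^*$-algebras}, Lecture Notes in Math. 1132, Springer, 1985.

\bibitem[Zha]{Zha} S.~Zhang, \emph{Certain $C^*$-algebras with real rank zero and their corona and multiplier algebras I}, Pacific J. Math. \textbf{155} (1992).

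\end{thebibliography}
}
\end{document}
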